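\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ba}{\bar\alpha}
\newcommand{\bb}{\bar\beta}
\newcommand{\bg}{\bar\gamma}

\begin{document}
\title[Liebmann theorem for the Levi curvature]{Liebmann theorem for the Levi curvature in $\CC^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded convex domain in $\CC^2$ whose boundary has constant Levi curvature is a ball. No symmetry is assumed.
In every dimension we also obtain a sphere theorem under an explicit pinching of the support function.
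Both results rest on a divergence identity of Jerison--Lee type for the second fundamental form.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the equation
\begin{equation}\label{1.1}
 \ell=\text{constant}\quad\text{on}\quad M,
\end{equation}
where $M$ is a smooth, closed, connected real hypersurface of $\CC^{n+1}$ and $\ell$ is its Levi mean curvature.
If $\nu$ is a unit normal, $\II$ is the second fundamental form and $e_1,\dots,e_n$ is a unitary basis of the complex tangent space $H=TM\cap iTM$, then
$$\ell=\frac1{2n}\sum_{\alpha=1}^n\big[\II(e_\alpha,e_\alpha)+\II(ie_\alpha,ie_\alpha)\big].$$
For $n=1$ this is the Levi curvature. A sphere of radius $R$ with its outer normal has $\ell=1/R$.
We write $h=z\cdot\nu$ for the support function. It is an old question whether spheres are the only boundaries of bounded domains that satisfy (\ref{1.1}).
We answer it for convex domains of $\CC^2$, and we give a partial answer in all dimensions.

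\begin{theorem}\label{Thm1}
Let $\Omega\subset\CC^2$ be a bounded convex domain with smooth boundary. If $\partial\Omega$ has constant Levi curvature, then $\Omega$ is a ball.
\end{theorem}

\begin{theorem}\label{Thm2}
Let $M$ be a closed connected hypersurface immersed in $\CC^{n+1}$, $n\ge1$, with $\ell\equiv1$. Suppose that, for some choice of the origin,
\begin{equation}\label{1.2}
 \frac{3n+2}{5n+3}<h<3+\frac2n\quad\text{on}\quad M.
\end{equation}
Then $M$ is a sphere. For $n=1$ the upper bound is not needed.
\end{theorem}

Condition (\ref{1.2}) holds in every dimension if $5/8<h\le3$.

Both theorems come from one integral identity. Denote by $E$ the trace-free part of the Levi form, by $B$ the complex bilinear part of $\II$ on $H$,
and by $V$ the component of $\II$ that mixes $H$ with the direction $i\nu$. These tensors are defined in (\ref{2.2}) and (\ref{2.3}), and they vanish on spheres.

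\begin{theorem}\label{Thm3}
Let $M$ be a closed hypersurface immersed in $\CC^{n+1}$ with $\ell\equiv1$. For every choice of the origin and every $\lambda\in\mathbb{R}$,
\begin{equation}\label{1.3}
\begin{split}
\int_M\Big\{&\big[1-(1-2\lambda)h\big]|E|^2+\big[(2-\lambda)h-1\big]|B|^2+\big[\tfrac12+\lambda h\big]|V|^2\\
&+n\big[n+1-(3n+2)\lambda\big](1-h)\Big\}=0.
\end{split}
\end{equation}
\end{theorem}

For $n=1$ we have $E=0$, and the choice $\lambda=0$ gives
\begin{equation}\label{1.4}
 \int_M(2h-1)|B|^2+\frac12\int_M|V|^2+2\int_M(1-h)=0.
\end{equation}
The last integral is nonnegative by an inequality of Martino and Montanari \cite{MM}. The first is nonnegative once we know that $\Omega$ contains a ball of radius $1/2$.
Convexity bounds the normal curvatures by $2$ in the complex tangent directions, but it gives no bound in the direction $i\nu$, so Blaschke's rolling theorem is not available.
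We show in Lemma \ref{lem-2} that the ball exists nevertheless, with exactly the radius that (\ref{1.4}) requires. Theorem \ref{Thm1} follows.
Theorem \ref{Thm2} is obtained by choosing $\lambda$ so that the last term of (\ref{1.3}) disappears.

The Levi curvature goes back to Bedford and Gaveau \cite{BG}. Equation (\ref{1.1}) is degenerate elliptic at every point.
In $\CC^2$, Citti, Lanconelli and Montanari \cite{CLM} proved that Lipschitz graphs with smooth nonvanishing Levi curvature in the viscosity sense are smooth.
Montanari and Lanconelli \cite{ML} proved strong comparison principles for the Levi curvatures. These do not lead to a sphere theorem, because
the reflection in a real hyperplane is neither holomorphic nor antiholomorphic, and so the method of moving planes cannot be used.

To our knowledge, all earlier sphere theorems for (\ref{1.1}) assume a symmetry or a further condition on the curvature.
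Hounie and Lanconelli treated Reinhardt domains of $\CC^2$ in \cite{HL1}, and a class of Reinhardt domains of higher dimension in \cite{HL2}.
Klingenberg \cite{Kl} imposed conditions on the second fundamental form, and Monti and Morbidelli \cite{MoMo} classified Levi umbilical hypersurfaces for $n\ge2$.
Martino and Montanari \cite{MM} treated star-shaped domains whose Euclidean mean curvature does not exceed the Levi curvature.
The work closest to ours is that of Martino and Tralli \cite{MT1}. They proved a Jellett type theorem in $\CC^2$ under an additional hypothesis, and they applied it to star-shaped domains with circular symmetry.
We know of no earlier result that covers all convex domains. We do not settle the question for general nonconvex domains of $\CC^2$, nor for general convex domains when $n\ge2$.

For the Euclidean mean curvature, the corresponding results are due to Jellett \cite{Je} for star-shaped surfaces, to Liebmann \cite{Lie} for convex surfaces and to Alexandrov \cite{Al} for embedded hypersurfaces.
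Reilly \cite{Re} and Ros \cite{Ros} proved Alexandrov's theorem by integration. The integral proofs use the Minkowski formula, which for mean curvature one reads
\begin{equation}\label{1.5}
 \int_M(1-h)=0.
\end{equation}
The Minkowski formula for the Levi curvature holds when $V=0$ (see \cite{Mi}), but it fails in general (see \cite{MT2}). This is the main obstacle.

A similar obstacle is met in the CR Yamabe problem. Obata's argument \cite{Ob} uses one divergence-free tensor, and in CR geometry the analogous tensors are not divergence-free.
Jerison and Lee \cite{JL} repaired the argument by adding a third tensor, together with terms that contain the derivative in the Reeb direction.
Ma and Ou \cite{MO} explained their identity by computing the divergences of the three tensors $D_{\alpha\beta}$, $E_{\alpha\bb}$, $G_\alpha$ one at a time.
They also extended it to a family of identities with remainder terms, whose sign then has to be controlled. This gave the Liouville theorem for the subcritical equation on the Heisenberg group; see \cite{Li} for the critical equation.
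We take our method from \cite{MO} and carry it over to extrinsic geometry. The tensors $B$, $E$, $V$ replace $D$, $E$, $G$, and the imaginary part of the complex support function replaces the Reeb derivative of the solution.
The failure of (\ref{1.5}) appears in (\ref{1.3}) as a remainder term, and it has a favorable sign.

In section 2 we fix the notation, establish the divergence identity and deduce Theorem \ref{Thm3}. Section 3 contains the proof of Theorem \ref{Thm1}, and section 4 that of Theorem \ref{Thm2}.

\section{An identity of Jerison--Lee type}

Let $\langle\xi,\zeta\rangle=\sum_j\xi_j\bar\zeta_j$ and $\xi\cdot\zeta=\re\langle\xi,\zeta\rangle$. Greek indices run from $1$ to $n$ and are summed when repeated.
Complex conjugation exchanges barred and unbarred indices. Choose a local unitary frame $e_1,\dots,e_n,\nu$ along $M$, and write
\begin{equation}\label{2.1}
 dz=\theta^\alpha e_\alpha+i\theta\,\nu,\qquad d\nu=\omega^\alpha e_\alpha+i\omega\,\nu,\qquad de_\alpha=\omega_\alpha^{\ \beta}e_\beta-\omega^{\ba}\nu .
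\end{equation}
The forms $\theta$ and $\omega$ are real. Since $\II=d\nu\cdot dz$ is symmetric, we have
\begin{equation}\label{2.2}
 \omega^\alpha=L_{\beta\ba}\theta^\beta+B_{\ba\bb}\theta^{\bb}+V_{\ba}\theta,\qquad
 \omega=a\,\theta+\tfrac12\big(V_\alpha\theta^\alpha+V_{\ba}\theta^{\ba}\big),
\end{equation}
with $L$ Hermitian, $B$ symmetric and $a$ real. Here $L$ is the Levi form and $L_{\alpha\ba}=n\ell$. From now on $\ell\equiv1$, and we put
\begin{equation}\label{2.3}
 E_{\alpha\bb}=L_{\alpha\bb}-\delta_{\alpha\bb}.
\end{equation}
The norms are $|E|^2=E_{\alpha\bb}E_{\beta\ba}$, $|B|^2=B_{\alpha\beta}B_{\ba\bb}$ and $|V|^2=V_\alpha V_{\ba}$.

The forms $\omega_\alpha^{\ \beta}$ define a unitary connection $D$ on $H$. For a tensor $S$ we write
$DS=S_{,\alpha}\theta^\alpha+S_{,\ba}\theta^{\ba}+S_{,0}\theta$. Let $Z_\alpha,Z_{\ba},T$ be the frame dual to $\theta^\alpha,\theta^{\ba},\theta$.
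Differentiating the first two equations of (\ref{2.1}), we get
\begin{equation}\label{2.4}
\begin{split}
 D\theta^\alpha&=i\theta\wedge\omega^\alpha,\qquad
 d\theta=iL_{\alpha\bb}\theta^\alpha\wedge\theta^{\bb}-\tfrac i2\theta\wedge\big(V_\alpha\theta^\alpha-V_{\ba}\theta^{\ba}\big),\\
 D\omega^\alpha&=i\omega\wedge\omega^\alpha,\qquad d\omega=i\omega^\alpha\wedge\omega^{\ba}.
\end{split}
\end{equation}
With (\ref{2.2}) and the first line of (\ref{2.4}), the two equations of the second line become
\begin{align*}
 i\omega\wedge\omega^\alpha={}&DL_{\beta\ba}\wedge\theta^\beta+DB_{\ba\bb}\wedge\theta^{\bb}+DV_{\ba}\wedge\theta\\
 &+i\theta\wedge\big(L_{\beta\ba}\omega^\beta-B_{\ba\bb}\omega^{\bb}\big)+V_{\ba}\,d\theta,\\
 i\omega^\alpha\wedge\omega^{\ba}={}&da\wedge\theta+a\,d\theta+\tfrac12\big(DV_\alpha\wedge\theta^\alpha+DV_{\ba}\wedge\theta^{\ba}\big)\\
 &+\tfrac i2\theta\wedge\big(V_\alpha\omega^\alpha-V_{\ba}\omega^{\ba}\big).
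\end{align*}
Compare the coefficients of $\theta^\gamma\wedge\theta^\beta$, $\theta^\beta\wedge\theta^{\bg}$ and $\theta\wedge\theta^\beta$ in the first of these, and those of $\theta\wedge\theta^\beta$ in the second.
This gives the Codazzi equations
\begin{align}
 L_{\beta\ba,\gamma}-L_{\gamma\ba,\beta}&=\tfrac i2\big(V_\gamma L_{\beta\ba}-V_\beta L_{\gamma\ba}\big),\notag\\
 B_{\ba\bg,\beta}-L_{\beta\ba,\bg}&=\tfrac i2V_\beta B_{\ba\bg}-\tfrac i2V_{\bg}L_{\beta\ba}-iV_{\ba}L_{\beta\bg},\notag\\
 V_{\ba,\beta}-L_{\beta\ba,0}&=i\big(L_{\beta\bg}L_{\gamma\ba}-B_{\beta\gamma}B_{\bg\ba}-aL_{\beta\ba}\big),\notag\\
 a_{,\beta}-\tfrac12V_{\beta,0}&=\tfrac{3i}2\big(L_{\beta\bg}V_\gamma-B_{\beta\gamma}V_{\bg}\big)-\tfrac i2aV_\beta.\label{2.5}
\end{align}
Since $L_{\alpha\ba}=n$ is constant and $|L|^2=n+|E|^2$, the traces of the first three are
\begin{align}
 E_{\beta\ba,\alpha}&=\tfrac i2L_{\beta\ba}V_\alpha-\tfrac{in}2V_\beta,\label{2.6}\\
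 B_{\ba\bb,\alpha}&=\tfrac i2B_{\ba\bb}V_\alpha-iL_{\alpha\bb}V_{\ba}-\tfrac{in}2V_{\bb},\label{2.7}\\
 V_{\ba,\alpha}&=i\big[|E|^2-|B|^2-n(a-1)\big].\label{2.8}
\end{align}
Thus the divergences of $E$ and $B$ are expressed through $V$, and $V_{\ba,\alpha}$ is purely imaginary. This is the structure that makes the method of \cite{MO} work here.

The form $\Xi=\frac i2\theta^\alpha\wedge\theta^{\ba}$ is the restriction of the K\"ahler form of $\CC^{n+1}$, so it is closed.
The area element is $\theta\wedge\Xi^n/n!$, and its contraction with $X_{\ba}Z_\alpha+X_0T$ is
$$-\tfrac i2X_{\ba}\,\theta\wedge\theta^{\ba}\wedge\frac{\Xi^{n-1}}{(n-1)!}+X_0\frac{\Xi^n}{n!}.$$
Differentiating this form by means of (\ref{2.4}), we find
\begin{equation}\label{2.9}
 \dv\big(X_{\ba}Z_\alpha+X_0T\big)=X_{\ba,\alpha}+\tfrac i2V_\alpha X_{\ba}+X_{0,0}.
\end{equation}

Finally we decompose the position vector as
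$$z=\psi_{\ba}e_\alpha+\phi\,\nu,\qquad \phi=\langle z,\nu\rangle=h+i\tau .$$
By (\ref{2.1}) we have $D\psi_{\ba}=\theta^\alpha-\phi\,\omega^\alpha$ and $d\phi=i\theta+\psi_{\ba}\omega^{\ba}-i\phi\,\omega$. Hence
\begin{equation}\label{2.10}
 \psi_{\ba,\beta}=\delta_{\beta\ba}-\phi L_{\beta\ba},\qquad \psi_{\alpha,\beta}=-\bar\phi B_{\alpha\beta},\qquad \psi_{\ba,0}=-\phi V_{\ba},
\end{equation}
\begin{equation}\label{2.11}
 \tau_{,\beta}=\tfrac i2\big(L_{\beta\ba}\psi_\alpha-B_{\alpha\beta}\psi_{\ba}\big)-\tfrac12hV_\beta,\qquad
 \tau_{,0}=1+\im(V_\alpha\psi_{\ba})-ah.
\end{equation}

We can now state the identity. Define two complex vector fields on $M$ by
\begin{align*}
 \mathcal A={}&\big[(a+n+1)\psi_{\ba}+E_{\beta\ba}\psi_{\bb}-2B_{\ba\bb}\psi_\beta+(\tau-i)V_{\ba}\big]Z_\alpha
 -\big[\tfrac12V_\alpha\psi_{\ba}+n\tau\big]T,\\
 \mathcal B={}&\big[-(3n+2)\psi_{\ba}-2E_{\beta\ba}\psi_{\bb}+B_{\ba\bb}\psi_\beta-2\tau V_{\ba}\big]Z_\alpha .
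\end{align*}
They do not depend on the choice of the frame.

\begin{proposition}\label{Pro-1}
If $\ell\equiv1$, then
\begin{align}
 \re\dv\mathcal A&=(1-h)|E|^2+(2h-1)|B|^2+\tfrac12|V|^2+n(n+1)(1-h),\label{2.12}\\
 \re\dv\mathcal B&=h\big(2|E|^2-|B|^2+|V|^2\big)-n(3n+2)(1-h).\label{2.13}
\end{align}
\end{proposition}

\begin{remark}
The term $\tau V_{\ba}$ plays the role of the term $\sqrt{-1}f_0G_\alpha$ in the identity of \cite{JL,MO}.
Like that identity, (\ref{2.12}) and (\ref{2.13}) have no term that is linear in the three tensors.
\end{remark}

\begin{proof}[Proof of Proposition \ref{Pro-1}]
We compute the real parts $\mathcal L_1,\dots,\mathcal L_7$ of the divergences of the fields
\begin{gather*}
 \psi_{\ba}Z_\alpha,\qquad E_{\beta\ba}\psi_{\bb}Z_\alpha,\qquad B_{\ba\bb}\psi_\beta Z_\alpha,\qquad \tau V_{\ba}Z_\alpha,\\
 -iV_{\ba}Z_\alpha,\qquad \tau T,\qquad a\psi_{\ba}Z_\alpha-\tfrac12V_\alpha\psi_{\ba}T,
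\end{gather*}
in this order, using (\ref{2.9}) each time. Three mixed terms will occur:
$$w=\re\big(i\psi_\alpha V_{\ba}\big),\qquad w_L=\re\big(iL_{\beta\ba}\psi_\alpha V_{\bb}\big),\qquad w_B=\re\big(iB_{\ba\bb}\psi_\alpha V_\beta\big).$$
By conjugation,
\begin{gather*}
 \re\big(i\psi_{\ba}V_\alpha\big)=-w,\qquad \re\big(iL_{\beta\ba}\psi_{\bb}V_\alpha\big)=-w_L,\\
 \re\big(iB_{\alpha\beta}\psi_{\ba}V_{\bb}\big)=-w_B .
\end{gather*}

First, (\ref{2.10}) gives
\begin{equation}\label{2.14}
 \mathcal L_1=\re\big[n-n\phi+\tfrac i2V_\alpha\psi_{\ba}\big]=n(1-h)-\tfrac12w.
\end{equation}

Next we use (\ref{2.6}), (\ref{2.10}) and the fact that $E$ is trace-free:
\begin{equation}\label{2.15}
\begin{split}
 \mathcal L_2&=\re\Big[\big(\tfrac i2L_{\beta\ba}V_\alpha-\tfrac{in}2V_\beta\big)\psi_{\bb}-\phi|E|^2+\tfrac i2V_\alpha E_{\beta\ba}\psi_{\bb}\Big]\\
 &=-w_L+\tfrac{n+1}2w-h|E|^2 .
\end{split}
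\end{equation}
In the same way, by (\ref{2.7}) and (\ref{2.10}),
\begin{equation}\label{2.16}
\begin{split}
 \mathcal L_3&=\re\Big[\big(\tfrac i2B_{\ba\bb}V_\alpha-iL_{\alpha\bb}V_{\ba}-\tfrac{in}2V_{\bb}\big)\psi_\beta-\bar\phi|B|^2+\tfrac i2V_\alpha B_{\ba\bb}\psi_\beta\Big]\\
 &=w_B-w_L-\tfrac n2w-h|B|^2 .
\end{split}
\end{equation}

By (\ref{2.8}),
$$\dv(V_{\ba}Z_\alpha)=i\big[|E|^2-|B|^2-n(a-1)+\tfrac12|V|^2\big],$$
which is purely imaginary. Together with (\ref{2.11}), this yields
\begin{align}
 \mathcal L_4&=\re\big(\tau_{,\alpha}V_{\ba}\big)=\tfrac12w_L+\tfrac12w_B-\tfrac12h|V|^2,\label{2.17}\\
 \mathcal L_5&=|E|^2-|B|^2-n(a-1)+\tfrac12|V|^2,\label{2.18}\\
 \mathcal L_6&=\tau_{,0}=1+w-ah.\label{2.19}
\end{align}

Finally, by (\ref{2.5}) and (\ref{2.10}),
\begin{equation}\label{2.20}
\begin{split}
 \mathcal L_7&=\re\Big[\big(a_{,\beta}-\tfrac12V_{\beta,0}\big)\psi_{\bb}+a\big(n-n\phi+\tfrac i2V_\alpha\psi_{\ba}\big)+\tfrac12\phi|V|^2\Big]\\
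 &=\tfrac32w_B-\tfrac32w_L+na(1-h)+\tfrac12h|V|^2 .
\end{split}
\end{equation}

By the definition of $\mathcal A$,
$$\re\dv\mathcal A=(n+1)\mathcal L_1+\mathcal L_2-2\mathcal L_3+\mathcal L_4+\mathcal L_5-n\mathcal L_6+\mathcal L_7 .$$
In this sum the coefficients of $w_B$, $w_L$ and $w$ are
$$-2+\tfrac12+\tfrac32,\qquad -1+2+\tfrac12-\tfrac32,\qquad -\tfrac{n+1}2+\tfrac{n+1}2+n-n,$$
and all three vanish. The terms $h|V|^2$ cancel, and so do the terms $-n(a-1)-n(1-ah)+na(1-h)$. What remains is (\ref{2.12}). Likewise
$$\re\dv\mathcal B=-(3n+2)\mathcal L_1-2\mathcal L_2+\mathcal L_3-2\mathcal L_4 .$$
Here the coefficients of $w_B$, $w_L$ and $w$ are $1-1$, $2-1-1$ and $\frac{3n+2}2-(n+1)-\frac n2$. They vanish again, and we are left with (\ref{2.13}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
Integrate $\re\dv(\mathcal A+\lambda\mathcal B)$ over $M$ and apply Proposition \ref{Pro-1}.
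\end{proof}

\begin{remark}\label{rem-sphere}
Suppose that $M$ is closed and connected, $\ell\equiv1$, and $E=B=V=0$. Then (\ref{2.8}) gives $a=1$, so $d(z-\nu)=0$ by (\ref{2.1}) and (\ref{2.2}). Hence $M$ is a unit sphere.
\end{remark}

\section{Proof of Theorem \ref{Thm1}}

We need two lemmas, whose proofs are postponed to the end of the section. Both hold in every dimension $n\ge1$. The first is a special case of a result of Martino and Montanari \cite{MM}.

\begin{lemma}\label{lem-1}
Let $\Omega\subset\CC^{n+1}$ be a bounded domain with smooth boundary $M$, and suppose that $\ell\equiv1$ for the outer normal. Then
\begin{equation}\label{3.1}
 \int_M(1-h)\ge0 .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem-2}
Let $\Omega\subset\CC^{n+1}$ be a bounded convex domain with smooth boundary, and let $\kappa>0$. Suppose that
\begin{equation}\label{3.2}
 \II(X,X)\le\kappa|X|^2\quad\text{for all}\quad X\in H .
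\end{equation}
Then $\Omega$ contains an open ball of radius $1/\kappa$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Let $M=\partial\Omega$, with the outer normal. At a point of $M$ farthest from the origin, $\II$ is positive definite.
So the constant $\ell$ is positive, and after a dilation we may assume that $\ell\equiv1$. As $n=1$, we have $E=0$ and
$$\II(X,X)+\II(iX,iX)=2|X|^2\quad\text{for}\quad X\in H.$$
Both terms on the left are nonnegative by convexity, so (\ref{3.2}) holds with $\kappa=2$.
By Lemma \ref{lem-2}, we may choose the origin so that $\Omega$ contains the ball of radius $1/2$ about it.
Every tangent hyperplane of $M$ misses this ball, and therefore
\begin{equation}\label{3.3}
 h\ge\tfrac12\quad\text{on}\quad M .
\end{equation}

By (\ref{3.3}) and Lemma \ref{lem-1}, the three terms in (\ref{1.4}) are nonnegative, so each of them is zero. In particular
\begin{equation}\label{3.4}
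 V\equiv0,\qquad\int_M(1-h)=0 .
\end{equation}
Integrating (\ref{2.13}) with $n=1$ and using (\ref{3.4}), we obtain
$$\int_Mh|B|^2=\int_Mh|V|^2-5\int_M(1-h)=0 .$$
Thus $B\equiv0$ by (\ref{3.3}), and $M$ is a sphere by Remark \ref{rem-sphere}.
\end{proof}

\begin{remark}
Convexity was used only to obtain (\ref{3.3}). So any bounded domain of $\CC^2$ with smooth connected boundary, $\ell\equiv1$ and $h\ge1/2$ is a ball.
\end{remark}

It remains to prove the two lemmas. For the first we include the short argument, which is a complex version of those in \cite{Re,Ros}.

\begin{proof}[Proof of Lemma \ref{lem-1}]
Let $u\in C^\infty(\overline\Omega)$ solve $\Delta u=2n+2$ in $\Omega$, with $u=0$ on $M$. Then $u<0$ in $\Omega$ and $\nabla u=|\nabla u|\nu$ on $M$.
Write $u_{j\bar k}=\partial^2u/\partial z_j\partial\bar z_k$, and sum Latin indices from $1$ to $n+1$. Since $u_{j\bar j}=\frac{n+1}2$, the Cauchy--Schwarz inequality gives
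\begin{equation}\label{3.5}
 \frac{n(n+1)}4\ge u_{j\bar j}u_{k\bar k}-u_{j\bar k}u_{k\bar j}
 =\frac{\partial}{\partial z_j}\big(u_{\bar j}u_{k\bar k}-u_{\bar k}u_{k\bar j}\big).
\end{equation}
On $M$ we have $u_{\bar j}=\frac12|\nabla u|\nu_j$, and
\begin{align*}
 u_{k\bar k}-u_{k\bar j}\nu_k\bar\nu_j&=\frac14\sum_\alpha\big[\nabla^2u(e_\alpha,e_\alpha)+\nabla^2u(ie_\alpha,ie_\alpha)\big]\\
 &=\frac n2|\nabla u|\,\ell=\frac n2|\nabla u| .
\end{align*}
By the divergence theorem, the integral over $\Omega$ of the right side of (\ref{3.5}) is
$$\frac12\int_M\bar\nu_j\big(u_{\bar j}u_{k\bar k}-u_{\bar k}u_{k\bar j}\big)=\frac n8\int_M|\nabla u|^2 .$$
Hence
$$\int_M|\nabla u|^2\le(2n+2)|\Omega|=\int_M|\nabla u|=\int_Mh,$$
where the two equalities follow from the divergence theorem. Consequently
$$0\le\int_M\big(1-|\nabla u|\big)^2\le\int_M(1-h).\qedhere$$
\end{proof}

For the second lemma, we show that (\ref{3.2}) makes a certain homogeneous function convex on isotropic planes, and that this partial convexity gives the inequality we need at the origin.
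Kirchheim and Kristensen \cite{KK} proved a result of the same flavor for a fixed cone of directions. Here the admissible directions depend on the point, and we do not use their theorem.
The three-vector argument in Step 2 is reminiscent of the $T_N$ configurations in the theory of rank-one convexity.

\begin{proof}[Proof of Lemma \ref{lem-2}]
We may assume that $\II$ is positive definite. Indeed, place the origin in $\Omega$ and let $\mu$ be the Minkowski functional of $\Omega$.
For $\epsilon>0$, the domain $\{\mu^2+\epsilon|z|^2<1\}$ is contained in $\Omega$ and has positive definite second fundamental form.
Its boundary converges smoothly to $\partial\Omega$ as $\epsilon\to0$, so it satisfies (\ref{3.2}) with $\kappa+o(1)$ in place of $\kappa$.
The general case therefore follows by letting $\epsilon\to0$.

Put
$$p(\xi)=\sup_{z\in\Omega}z\cdot\xi,\qquad g(\xi)=p(\xi)-\frac{|\xi|}\kappa,\qquad \sigma(\xi,\zeta)=\im\langle\xi,\zeta\rangle .$$
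The function $g$ is continuous and positively homogeneous of degree one, and it is smooth away from $0$.

\medskip
\noindent\emph{Step 1.} We claim that
\begin{align}
 g(\xi+\zeta)&\le g(\xi)+g(\zeta)&&\text{if }\sigma(\xi,\zeta)=0,\label{3.6}\\
 \nabla g(\xi)\cdot\zeta&\le g(\zeta)&&\text{if }\sigma(\xi,\zeta)=0\text{ and }\xi\ne0 .\label{3.7}
\end{align}

Let $|\xi|=1$, and let $S$ be the shape operator of $\partial\Omega$ at the point with outer normal $\xi$.
The Hessian $\nabla^2p(\xi)$ annihilates $\xi$ and equals $S^{-1}$ on $\xi^\perp$ (see \cite[Section 2.5]{Sc}).
If $\sigma(\xi,\zeta)=0$, then $\zeta=t\xi+X$, where $t\in\mathbb R$ and $X$ is orthogonal to both $\xi$ and $i\xi$. Thus $X\in H$ at that point.
By the Cauchy--Schwarz inequality and (\ref{3.2}),
$$|X|^4\le(SX\cdot X)(S^{-1}X\cdot X)\le\kappa|X|^2\,(S^{-1}X\cdot X).$$
It follows that
$$\nabla^2g(\xi)(\zeta,\zeta)=S^{-1}X\cdot X-\frac{|X|^2}{\kappa}\ge0 .$$

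Now let $\Pi$ be a real two-dimensional subspace on which $\sigma$ vanishes. We have shown that $g$ is convex on every segment in $\Pi\setminus\{0\}$, and by continuity it is convex on $\Pi$.
Since $n\ge1$, any two vectors with $\sigma(\xi,\zeta)=0$ lie in such a subspace. So (\ref{3.6}) follows from convexity and homogeneity.
To get (\ref{3.7}), apply (\ref{3.6}) to $\xi$ and $t\zeta$, divide by $t$ and let $t\downarrow0$.

\medskip
\noindent\emph{Step 2.} We claim that
\begin{equation}\label{3.8}
 \xi_1+\dots+\xi_m=0\quad\Longrightarrow\quad g(\xi_1)+\dots+g(\xi_m)\ge0 .
\end{equation}

We argue by induction on $m$, the case $m=1$ being trivial. Let $m\ge2$. If $\sigma(\xi_j,\xi_k)=0$ for some $j\ne k$, we replace these two vectors by their sum.
Then (\ref{3.6}) and the induction hypothesis give the claim.

Suppose therefore that $\sigma(\xi_j,\xi_k)\ne0$ whenever $j\ne k$. Draw an arrow from $j$ to $k$ when $\sigma(\xi_j,\xi_k)>0$, so that any two indices are joined by exactly one arrow.
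Because $\sum_k\sigma(\xi_j,\xi_k)=0$, at least one arrow leaves each index. Hence there is a directed cycle.
A shortest directed cycle has length three, since a chord of a longer cycle would produce a shorter one.
After relabeling and choosing a constant $c>0$, we may thus assume that the numbers
$$s_1=c\,\sigma(\xi_2,\xi_3),\qquad s_2=c\,\sigma(\xi_3,\xi_1),\qquad s_3=c\,\sigma(\xi_1,\xi_2)$$
satisfy $s_1=1$ and $0<s_2,s_3\le1$. Put $\eta=s_1\xi_1+s_2\xi_2+s_3\xi_3$. Then
$$c\,\sigma(\eta,\xi_1)=-s_2s_3+s_3s_2=0,$$
and in the same way $\sigma(\eta,\xi_2)=\sigma(\eta,\xi_3)=0$.

If $\eta\ne0$, let $\xi=\eta$. If $\eta=0$, let $\xi$ be any nonzero vector with $\sigma(\xi,\xi_j)=0$ for $j=1,2,3$; there is one because the real dimension is at least four.
In both cases $g(\eta)=\nabla g(\xi)\cdot\eta$, so (\ref{3.7}) gives
$$g(\eta)=\sum_{j=1}^3s_j\,\nabla g(\xi)\cdot\xi_j\le\sum_{j=1}^3s_j\,g(\xi_j).$$
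Using homogeneity, and then (\ref{3.6}) with $\sigma(\eta,\xi_2)=0$, we obtain
\begin{align*}
 g(\xi_1)+g(\xi_2)+g(\xi_3)&\ge g(\eta)+g\big((1-s_2)\xi_2\big)+g\big((1-s_3)\xi_3\big)\\
 &\ge g\big(\eta+(1-s_2)\xi_2\big)+g\big((1-s_3)\xi_3\big).
\end{align*}
The two vectors in the last line add up to $\xi_1+\xi_2+\xi_3$. So we have reduced the number of vectors by one, and the induction hypothesis gives (\ref{3.8}).

\medskip
\noindent\emph{Step 3.} Let $\rho$ be the radius of a largest open ball contained in $\Omega$, and take its center as the origin. Then $p\ge\rho$ on the unit sphere, and the compact set
$$\mathcal N=\{\xi:\ |\xi|=1,\ p(\xi)=\rho\}$$
is not empty. Its convex hull contains $0$. Otherwise there would be a vector $y$ with $y\cdot\xi<0$ on $\mathcal N$.
For small $t>0$ we would then have $p(\xi)-t\,y\cdot\xi>\rho$ on the whole unit sphere, and $\Omega$ would contain a larger ball with center $ty$.

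So there are $\nu_1,\dots,\nu_m\in\mathcal N$ and $t_j>0$ with $\sum t_j=1$ and $\sum t_j\nu_j=0$. By (\ref{3.8}),
$$0\le\sum_jg(t_j\nu_j)=\rho-\frac1\kappa .\qedhere$$
\end{proof}

\begin{remark}
Lemma \ref{lem-2} is a global statement, and it fails for unbounded domains. Let $u_1,u_2\in\CC^2$ be orthonormal over $\mathbb R$, with $|\sigma(u_1,u_2)|=\gamma<1$.
Consider the cylinder over the circle of radius $(1-\gamma^2)/2$ in the real plane that they span. It is convex and has $\ell\equiv1$, but its radius tends to $0$ as $\gamma\to1$.
\end{remark}

\section{Proof of Theorem \ref{Thm2}}

We apply Theorem \ref{Thm3} with $\lambda=\frac{n+1}{3n+2}$. The last term of (\ref{1.3}) then vanishes, so we need neither Lemma \ref{lem-1} nor embeddedness. We get
\begin{equation}\label{4.1}
\begin{split}
 \int_M\Big\{\Big(1-\frac{n}{3n+2}\,h\Big)|E|^2&+\Big(\frac{5n+3}{3n+2}\,h-1\Big)|B|^2\\
 &+\Big(\frac12+\frac{n+1}{3n+2}\,h\Big)|V|^2\Big\}=0 .
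\end{split}
\end{equation}
Under (\ref{1.2}), the three coefficients in (\ref{4.1}) are positive on $M$. Hence $E=B=V=0$, and $M$ is a sphere by Remark \ref{rem-sphere}.
If $n=1$, then $E=0$ from the start, and only the lower bound in (\ref{1.2}) is used. \qed

\begin{remark}
For $n\ge2$ and a convex domain with $\ell\equiv1$, Lemma \ref{lem-2} gives only $h\ge\frac1{2n}$, and the term containing $E$ also calls for an upper bound on $h$.
This is why our proof of Theorem \ref{Thm1} does not extend to higher dimensions.
\end{remark}

\end{document}
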